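\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{fact}[definition]{Fact}
\newcommand\GG{\mathbb G}
\newcommand\G{\boldsymbol G}
\newcommand\Erw{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\one{\mathbf 1}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\eps{\varepsilon}
\newcommand\MC{\mathrm{MC}}
\newcommand\BW{\mathrm{BW}}
\newcommand\spins{\{\pm1\}}

\begin{document}
\title{Cuts and bisections on Bethe lattices:\\ the Zdeborov\'a--Boettcher conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

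\begin{abstract}
On the basis of the cavity method, Zdeborov\'a and Boettcher conjectured that for every $d\ge3$ the maximum cut and the minimum bisection of the random $d$-regular graph add up to the number of edges, up to $o(n)$ [J.\ Stat.\ Mech.\ (2010) P02020]. We disprove this conjecture for $d=3$ and $d=4$: along an infinite sequence of $n$ the sum falls short by $\Omega(n)$ with high probability. The proof adapts the random cavities of Coja-Oghlan and Perkins to zero temperature. We show that a spin glass with biased couplings starts to benefit from the bias in a continuous manner, and that just beyond this point its ground states can be balanced at no cost.
\hfill{\em MSC: 05C80, 82B44}
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Extremal cuts and the Bethe lattice}
For even $n$ let $\GG=\GG(n,d)$ be the uniformly random $d$-regular graph on $n$ vertices, also known as the Bethe lattice. Its {\em maximum cut} $\MC(\GG)$ is the largest number of edges across a partition of the vertices into two sets. Its {\em bisection width} $\BW(\GG)$ is the smallest number of edges across a partition into two sets of equal size. Both are ground state problems, the first for the Ising antiferromagnet and the second for the ferromagnet at magnetization zero.

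On a general graph neither number determines the other. But in 2010 Zdeborov\'a and Boettcher~\cite{ZB} observed that on the Bethe lattice the cavity method leads to the same equations for both problems, namely those of the $\pm J$ spin glass. Supported by simulations, they conjectured that for every $d\ge3$,
\begin{equation}\label{eqZB}
\MC(\GG)+\BW(\GG)=dn/2+o(n)
\end{equation}
with high probability (`w.h.p.'). Dembo, Montanari and Sen~\cite{DMS} confirmed \eqref{eqZB} up to an error of $o_d(\sqrt d)\,n$ for large $d$. We show that the exact identity is false.

\begin{theorem}\label{Thm_main}
Let $d\in\{3,4\}$. There exist $c>0$ and an infinite sequence of even integers $n$ along which w.h.p.
$$\MC(\GG)+\BW(\GG)\le dn/2-cn.$$
\end{theorem}

The proof does not provide a value of $c$ and does not decide \eqref{eqZB} for $d\ge5$. The subsequence arises because we do not prove that $\Erw[\BW(\GG)]/n$ converges. If it does, the bound holds for all large even $n$.

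\subsection{The biased spin glass}
For $t\in[-1,1]$ let $\G_t(n)$ be the multigraph obtained by pairing $dn$ half-edges, $d$ at each of $n$ vertices, uniformly at random, and by giving the edges independent signs $J_{uv}\in\spins$ of mean $t$. A configuration $\sigma\in\spins^n$ {\em violates} the edge $uv$ if $\sigma_u\sigma_v\ne J_{uv}$. For a signed graph $G$ let $H_G(\sigma)$ be the number of violated edges, and set
$$e_n(t)=\frac1n\Erw\min_\sigma H_{\G_t(n)}(\sigma),\qquad
\beta_n(t)=\frac1n\Erw\min_{\sigma:\sum_v\sigma_v=0}H_{\G_t(n)}(\sigma),\qquad \bar e(t)=\limsup_{n\to\infty}e_n(t).$$
Thus, $\beta_n(1)$ measures the bisection width, $e_n(-1)$ the number of edges outside a maximum cut, and $e_n(0)$ the ground state energy of the spin glass. The following theorem locates the failure of \eqref{eqZB}.

\begin{theorem}\label{Thm_sg}
Let $d\in\{3,4\}$. Then $e_0=\lim_{n\to\infty}e_n(0)$ exists and
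$$\liminf_{n\to\infty}\beta_n(1)<e_0\le\liminf_{n\to\infty}e_n(-1).$$
\end{theorem}

\noindent The new assertion is the strict inequality.

\subsection{Discussion and related work}

\subsubsection*{Mathematical work}
The closest earlier result is that of Dembo, Montanari and Sen~\cite{DMS}, who expressed the terms of order $\sqrt d$ in both problems through the Sherrington--Kirkpatrick model. For the related maximum bisection problem see Huang~\cite{Huang} and Aronow and Lopatto~\cite{AL}, and for a recent account of open problems on bisections see~\cite{Bandeira}. The interpolation method~\cite{BGT,FL,Guerra,Salez} yields good upper bounds on the maximum cut~\cite{CLMS}, and the M\'ezard--Parisi formula has lately been proved for classes of spin glasses with Poisson degrees~\cite{OpenAI,PanchenkoMP}. These bounds and formulas rely on a convexity condition that the minimum bisection problem does not satisfy.

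Our principal tool comes from Coja-Oghlan and Perkins~\cite{CP}. They overcome the rigidity of the regular graph by deleting a large {\em random} number of vertices and edges. Re-inserting a few of them then hardly changes the distribution of the graph. Hence, the joint law of the resulting `cavities' satisfies invariance identities and the cavity equations, and it determines the free energy via the scheme of Aizenman, Sims and Starr~\cite{ASS}. Invariance properties of this type go back to Aizenman and Contucci~\cite{AC} and Panchenko~\cite{Panchenko}. We carry out the construction at zero temperature, and we enlarge it so that invariance holds under arbitrary finite attachments.

We draw three consequences. First, invariance gives rise to an inner product on the algebra of attachments, in the manner of positive definite functions on semigroups~\cite{BCR}. For $d\le4$ a polynomial identity then excludes a discontinuous transition, a role played in ferromagnets by the GHS inequality~\cite{GHS}. Second, the ground states locally form the solution set of a 2-SAT formula. This statement replaces the Bethe state decomposition of~\cite{CP}. Third, a second variation in the spirit of de Almeida and Thouless~\cite{AT} shows that this formula has few long implications.

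\subsubsection*{The physics perspective}
The reasoning behind \eqref{eqZB} is that magnetization zero should force the distribution of the cavity fields to be symmetric. However, with integer couplings a positive fraction of the spins can be flipped at no cost. These spins can absorb a small excess of plus spins among the frozen ones, while such an excess lowers the energy of a ferromagnet.

To make this rigorous we raise the bias $t$ just past the point $t_*$ where the unconstrained ground state energy drops below $e_0$. We show that there the ground states can be turned into bisections. Finally, we use that raising $t$ further to $1$ can only lower the cost of a bisection.

\subsection{Organization}
Section~\ref{Sec_prelim} contains preliminaries. In Section~\ref{Sec_energy} we bound the ground state energy in terms of cavities, and in Section~\ref{Sec_crit} we analyze the point $t_*$. Section~\ref{Sec_balance} deals with the balancing of ground states and contains the proofs of the two theorems.

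\section{Preliminaries}\label{Sec_prelim}

\subsection{Basics}
From here on $d\in\{3,4\}$. We use two standard facts about the pairing model~\cite{Wormald}. The multigraph is simple with probability bounded away from zero, and given this event it is distributed as $\GG$. Moreover, Azuma's inequality gives the following.

\begin{fact}\label{Fact_Azuma}
If a function $X$ of the signed pairing changes by $O(1)$ when two half-edges are exchanged or one sign is changed, then $\pr[|X-\Erw X|>x]\le2\exp(-\Omega(x^2/n))$. In particular, conditioning on an event of probability $1-O(1/n)$ changes $\Erw X$ by $o(1)$.
\end{fact}

The next lemma is the zero-temperature version of the usual positivity in the interpolation method.

\begin{lemma}\label{Lemma_psd}
Let $V$ be finite, let $H:\spins^V\to\RR\cup\{\infty\}$ have a finite minimum and let $L>0$. For $s=\pm1$ put
$$\Delta^s_{uv}=\min_\sigma\big(H(\sigma)+L\one\{\sigma_u\sigma_v\ne s\}\big)-\min_\sigma H(\sigma)\in[0,L].$$
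Then the matrices $\Delta^-$, $\Delta^-+\Delta^+$ and $\Delta^--\Delta^+$ are positive semidefinite.
\end{lemma}
\begin{proof}
Replace each minimum by $-\theta^{-1}\log\sum_\sigma\exp(-\theta\,\cdot\,)$. Let $C_{uv}$ be the mean of $\sigma_u\sigma_v$ under the distribution proportional to $\exp(-\theta H)$ and let $\rho=\tanh(\theta L/2)$. Then $\Delta^s_{uv}$ becomes $\theta^{-1}[\log(1+\rho)-\log(1+s\rho C_{uv})]$. Hence, each of the three matrices is an entrywise power series in the positive semidefinite matrix $C$ with non-negative coefficients. Apply Schur's product theorem and let $\theta\to\infty$.
\end{proof}

\begin{corollary}\label{Cor_mono}
If $t\le t'$, then $e_n(t')\le e_n(t)+o(1)$ and $\beta_n(t')\le\beta_n(t)+o(1)$.
\end{corollary}
\begin{proof}
Omit $\lceil\sqrt n\rceil$ edges and change the bias of the others from $t$ to $t'$ one at a time. Given the other edges, the current edge joins a random pair out of at least $2\sqrt n$ unpaired half-edges. Apply Lemma~\ref{Lemma_psd} with $L=1$, setting $H=\infty$ on unbalanced configurations in the case of $\beta_n$. The average of $\Delta^--\Delta^+$ over such pairs is at least $-O(n^{-1/2})$. So each step raises the expected minimum by at most $O(n^{-1/2})$.
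\end{proof}

\subsection{Cavity arrays}
A {\em gadget} is a function $g:\spins^m\to\RR$ of $m\ge0$ {\em inputs}. We write $(g\oplus g')(\sigma,\sigma')=g(\sigma)+g'(\sigma')$. The following object records the cost of prescribing the spins of $m$ cavities.

\begin{definition}
A {\em cavity array} is a random sequence of functions $f_m:\spins^m\to[0,\infty)$, $m\ge0$, such that the following conditions hold with $\Lambda(g)=\Erw\min_\sigma(f_m(\sigma)+g(\sigma))$.
\begin{description}
\item[CA1] $f_0=0$ and $f_m(\sigma)=\min_sf_{m+1}(\sigma,s)$.
\item[CA2] Changing one input changes $f_m$ by at most $d$.
\item[CA3] The law of $f_m$ is invariant under permutations of the inputs.
\item[CA4] $\Lambda(g\oplus g')=\Lambda(g)+\Lambda(g')$ for all gadgets $g,g'$.
\end{description}
\end{definition}

The laws of cavity arrays form a weakly compact set, on which each $\Lambda(g)$ is continuous. Further, $\Lambda$ is $1$-Lipschitz in the supremum norm and is not affected by dummy inputs.

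A {\em rooted gadget} is a function $y(\tau;\sigma)$ of a root spin $\tau$ and of inputs $\sigma$, considered up to the order of the inputs. For rooted gadgets and $s=\pm1$ we define
$$(yz)(\tau;\sigma,\sigma')=y(\tau;\sigma)+z(\tau;\sigma'),\qquad y^*(\tau;\sigma)=y(-\tau;\sigma),\qquad (D_sy)(\tau;\sigma)=\min_{\rho=\pm1}\big(\one\{\tau\rho\ne s\}+y(\rho;\sigma)\big).$$
So the product glues two gadgets at the root, and $D_s$ prepends an edge of sign $s$. The unit $1$ of the product is the zero function without inputs. Set $\lambda(y)=\Lambda(\min_\tau y(\tau;\cdot))$.

Let $\cA$ be the commutative algebra of {\em formal} real linear combinations of rooted gadgets, and extend $*$, $D_s$ and $\lambda$ linearly. We write $|y|$ for the sum of the coefficients of $y$ and put $\cA_0=\{y\in\cA:|y|=0\}$. A {\em mixture} is a convex combination of rooted gadgets. Let $m_s(\tau;\sigma)=\one\{\tau\sigma\ne s\}$ be a single edge, and for a bias $t$ let
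$$D=\frac{D_++D_-}2,\qquad a=\frac{m_++m_-}2,\qquad b=t\,\frac{m_+-m_-}2,\qquad w=a+b.$$
Thus $a$ is an unbiased edge and $w$ an edge of bias $t$. Directly from the definitions,
\begin{equation}\label{eqRules}
\lambda(y^*)=\lambda(y),\quad\lambda(yD_sz)=\lambda(zD_sy),\quad D_sm_+=m_s,\quad D_s1=1,\quad\lambda(1)=\lambda(m_s)=0.
\end{equation}
As $a^*=a$ and $b^*=-b$, we have $\lambda(a^ib^j)=0$ for odd $j$.

We call a cavity array {\em $t$-stationary} if
\begin{equation}\label{eqCavity}
\lambda\big(yD_s(w^{d-1})\big)=\lambda(ym_s)+|y|\lambda(w^{d-1})\qquad(y\in\cA,\ s=\pm1).
\end{equation}
This is the cavity equation: a new vertex attached to $d-1$ cavities behaves like a cavity.

\begin{lemma}\label{Lemma_forms}
For any cavity array the symmetric forms $\langle y,z\rangle=\lambda(yz^*)$ and $Q(y,z)=\lambda(yDz)$ are positive semidefinite on $\cA_0$. Moreover, with $\|y\|^2=\langle y,y\rangle$ we have $\|gy\|\le\|y\|$ for every rooted gadget $g$ and every $y\in\cA_0$.
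\end{lemma}
\begin{proof}
Let $y=\sum_ic_iy_i$ with rooted gadgets $y_i$ and $\sum_i c_i=0$. Take $N$ copies of each $y_i$, with separate roots and inputs, and let $H$ be the sum of all copies and of $f_m$ on their inputs. Let $L>2\max_i\|y_i\|_\infty$, so that an edge of strength $L$ between two roots is satisfied in every minimizer. If $u\ne v$ are the roots of copies of $y_i,y_j$, then {\bf CA4} gives
$$\Erw\Delta^-_{uv}=\lambda(y_iy_j^*)-\lambda(y_i)-\lambda(y_j).$$
Test $\Erw\Delta^-$ against the vector with entry $c_i/N$ at the root of each copy of $y_i$. As $N\to\infty$, Lemma~\ref{Lemma_psd} yields $\langle y,y\rangle\ge0$. The same argument with $\Delta^-+\Delta^+$ and $L=1$ gives $Q(y,y)\ge0$.

Next, let $u_j=\langle y,(gg^*)^jy\rangle$. Since $yy^*\in\cA_0$ and $\Lambda$ is Lipschitz, $u_j$ is bounded in $j$. Cauchy--Schwarz gives $u_j^2\le u_0u_{2j}$, whence $u_1^{2^i}\le u_0^{2^i-1}u_{2^i}$ for all $i$. Therefore $\|gy\|^2=u_1\le u_0$.
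\end{proof}

\subsection{Patches}
For any function $H(\alpha,\sigma)$ of finitely many spins $\alpha$ and $m$ inputs $\sigma$ we define the {\em profile}
$$F(\alpha)=\min_\sigma\big(f_m(\sigma)+H(\alpha,\sigma)\big)-\min_{\alpha',\sigma}\big(f_m(\sigma)+H(\alpha',\sigma)\big)$$
and the random set $\cS=\{\alpha:F(\alpha)=0\}$ of {\em ground states}. For every function $\varphi$ of $\alpha$, dominated convergence gives
\begin{equation}\label{eqProbe}
\Lambda\big(\min_\alpha(H+\eta\varphi)\big)=\Lambda\big(\min_\alpha H\big)+\eta\,\Erw\min_{\alpha\in\cS}\varphi(\alpha)+o(\eta)\qquad(\eta\downarrow0).
\end{equation}
If $\varphi$ is the indicator of a set $A$, the coefficient of $\eta$ equals $\pr[\cS\subset A]$. So these coefficients determine the law of $\cS$. Likewise, the functions $\varphi$ of a subset of the spins determine the law of the projection of $\cS$ to that subset.

A {\em patch} is a finite forest $T$ of maximum degree at most $d$ in which each vertex $v$ is joined to $d-\deg v$ inputs of its own by {\em legs}. Edges and legs carry signs, and $H(\alpha,\sigma)$ counts the violated edges and legs. In a {\em $t$-patch} the signs are independent with mean $t$, and independent of the array. An {\em $R$-ball} is a ball of radius $R$ in the $d$-regular tree.

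\section{The ground state energy}\label{Sec_energy}

\subsection{Outline}
For a cavity array and $\zeta\in\cA$ with $|\zeta|=1$ we introduce the Bethe functionals
$$\cB(\zeta)=\lambda\big((D\zeta)^d\big)-\frac d2\lambda(\zeta D\zeta),\qquad \cB_t=\lambda(w^d)-\frac d2\lambda(m_+w).$$

\begin{proposition}\label{Prop_lower}
For every cavity array and every mixture $\zeta$ we have $\liminf_{n\to\infty}e_n(0)\ge\cB(\zeta)$.
\end{proposition}

For a function $\hat H$ of the spins of a graph, the profile on a vertex set $U$ is $F_U(\alpha)=\min_{\sigma:\sigma|_U=\alpha}\hat H(\sigma)-\min\hat H$.

\begin{proposition}\label{Prop_upper}
For every $t\in[0,1]$ there is a $t$-stationary cavity array $f^t$ with $\bar e(t)\le\cB_t$. Furthermore, there are even integers $n_j\to\infty$, random signed graphs $G_j$ and random functions $\hat H_j$ of their spins with the following properties.
\begin{enumerate}[(i)]
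\item $G_j$ and $\G_t(n_j)$ can be coupled so that they differ in $o(n_j)$ vertices and edges, and $\|\hat H_j-H_{G_j}\|_\infty=o(n_j)$.
\item For every $R$ the neighborhoods of radius $R$ of two independent uniformly random vertices of $G_j$ are disjoint $R$-balls w.h.p. The signs of their edges and the profile of $\hat H_j$ on their union converge jointly in law to those of the corresponding $t$-patch under $f^t$.
\end{enumerate}
\end{proposition}

\noindent The two propositions are modeled on \cite[Sections 5 and 6]{CP}.

\subsection{Proof of Proposition~\ref{Prop_lower}}
Take $n$ vertices with $d$ half-edges each, and $dn$ independent samples from $\zeta$ with separate roots and inputs. Let $r=\lceil n^{2/3}\rceil$ and $M=dn-r$. For $0\le j\le M$ we insert $M$ edges with unbiased signs as follows. Each of the first $j$ edges joins two half-edges or two roots, according to a fair coin. Each later edge joins a half-edge to a root. All endpoints are drawn uniformly without replacement. With probability $1-o(n^{-2})$ at least $r/2$ half-edges and $r/2$ roots stay unused for every $j$, and we may disregard the complementary event.

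Let $A_j$ be the expected minimum of the sum of the gadgets, the array on their inputs and the number of violated edges. Since one edge changes the minimum by at most $1$, {\bf CA4} gives
$$A_0=n\lambda\big((D\zeta)^d\big)+O(r),\qquad A_M=ne_n(0)+\frac{dn}2\lambda(\zeta D\zeta)+O(r).$$
To compare $A_j$ with $A_{j-1}$, condition on everything except the $j$th edge and let $\Delta=(\Delta^-+\Delta^+)/2$ with $L=1$. Let $x$ be the distribution of the vertex of a uniformly random unused half-edge and $x'$ the uniform distribution on the unused roots. Up to an error of $O(1/r)$ from sampling without replacement, the conditional difference equals
$$\tfrac12x^\top\Delta x+\tfrac12x'^\top\Delta x'-x^\top\Delta x'=\tfrac12(x-x')^\top\Delta(x-x'),$$
which is non-negative by Lemma~\ref{Lemma_psd}. Hence $A_M\ge A_0-o(n)$.\qed

\subsection{Proof of Proposition~\ref{Prop_upper}}
Let $g_1,g_2,\ldots$ list all gadgets with rational values, possibly with repetitions, such that $g_i$ has at most $i$ inputs. Fix an integer $\omega$, and let $X,Y,Z_1,\ldots,Z_\omega$ be independent and uniform on $\{1,\ldots,\omega\}$. For large even $n$ the graph $G_{n,\omega}$ has
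$$N=n+X\ \text{ vertices}\qquad\text{and}\qquad M=dn/2-\omega^3-Y\ \text{ edges},$$
which form a uniformly random partial pairing of the $dN$ half-edges and have independent signs of mean $t$. For each $i\le\omega$ we attach $Z_i$ copies of $g_i$ to unpaired half-edges, drawn uniformly without replacement. Each input reads the spin of the vertex of its half-edge. Let $\hat H$ be the sum of these gadgets and the number of violated edges. At least $\omega^3$ half-edges remain unused; they are the {\em cavities}.

If we delete the $X$ extra vertices and complete the pairing at random, we obtain $\G_t(n)$. This alters $O_\omega(1)$ edges. Therefore $A_\omega(n)=\Erw\min\hat H=ne_n(t)+O_\omega(1)$, and by telescoping there are arbitrarily large even $n=n(\omega)$ with
\begin{equation}\label{eqIncrement}
A_\omega(n+2)-A_\omega(n)\ge2\bar e(t)-1/\omega.
\end{equation}
We pick $n(\omega)$ so large that all errors below that vanish as $n\to\infty$ for fixed $\omega$ also vanish as $\omega\to\infty$.

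List the cavities in random order and let $f_m$, $m\le\omega^3$, be the profile of $\hat H$ on the vertices of the first $m$. With probability $1-O_\omega(1/n)$ the unpaired half-edges lie on distinct vertices; otherwise put $f_m=0$. Then {\bf CA1}--{\bf CA3} hold. Pass to a subsequence $\omega_j$ along which $(f_m)_m$ converges in law to some $f^t$, and let $n_j,G_j,\hat H_j$ be the corresponding objects. This gives (i). Moreover, the expected increase of $\min\hat H$ upon attaching a fixed gadget $g$ to random cavities converges to $\Lambda(g)$. The other assertions rest on the observation that
\begin{equation}\label{eqShift}
\text{a fixed shift of finitely many of $N,M,Z_1,Z_2,\ldots$ changes their joint law by $O(1/\omega)$ in total variation.}
\end{equation}

Attaching $g_i$ to random cavities amounts to raising $Z_i$ by one. Hence, if we attach first $g_i$ and then $g$, \eqref{eqShift} yields $\Lambda(g_i\oplus g)=\Lambda(g_i)+\Lambda(g)$. Because $\Lambda$ is Lipschitz, {\bf CA4} follows.

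Joining two random cavities by an edge amounts to raising $M$ by one. Next, add a fixed number of $R$-balls, possibly with $R=0$, and pair their legs with random cavities, using signs of mean $t$. Up to relabeling, the result is the model with correspondingly larger $N,M$ and with uniformly random vertices marked as centers, conditioned on an event of probability $1-O_\omega(1/n)$. The event is that the neighborhoods of the centers are disjoint $R$-balls, all of whose remaining half-edges are paired with half-edges outside the balls. Indeed, given this event, deleting the balls leaves a uniformly random structure, in which the freed half-edges are a uniformly random tuple of cavities. Together with \eqref{eqShift} this proves (ii), because the profile of a patch depends continuously on $f_m$.

In the same way, add one vertex and pair $d-1$ of its half-edges with random cavities. Up to a negligible error in total variation, we obtain the model with $N+1$ vertices and $M+d-1$ edges, in which the remaining half-edge is a uniformly random cavity. For a rooted gadget $y$, attach $\min_\tau(ym_s)$ such that the input of $m_s$ is this cavity and the other inputs are random cavities. By \eqref{eqShift} the expected increase of the minimum tends to $\lambda(ym_s)$. Computed from the graph before the vertex was added, it tends to $\lambda(yD_s(w^{d-1}))-\lambda(w^{d-1})$. This is \eqref{eqCavity}.

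Finally, by Fact~\ref{Fact_Azuma} and \eqref{eqShift}, raising $(N,M)$ by $(1,d)$ adds $\lambda(w^d)+o(1)$ to the expected minimum, and raising it by $(0,1)$ adds $\lambda(m_+w)+o(1)$. Both statements remain true after any fixed shift of $(N,M)$. Passing from $n$ to $n+2$ raises $(N,M)$ by $(2,d)=2\,(1,d)-d\,(0,1)$. So the left side of \eqref{eqIncrement} converges to $2\cB_t$.\qed

\section{The critical bias}\label{Sec_crit}

\subsection{Outline}
The following identity is the reason why we assume $d\le4$.

\begin{lemma}\label{Lemma_identity}
For a $t$-stationary cavity array, $\cB(m_+)-\cB_t$ equals $0$ if $d=3$ and $\|b^2\|^2$ if $d=4$.
\end{lemma}
\begin{proof}
Taking $y=m_+$ in \eqref{eqCavity} and using \eqref{eqRules}, we obtain
\begin{equation}\label{eqEdge}
\lambda(m_+m_s)=\lambda\big(w^{d-1}(m_s-1)\big).
\end{equation}
Hence $\lambda(m_+b)=\lambda(w^{d-1}b)$, and so $\cB(m_+)-\cB_t=\lambda\big(a^d-w^d+\frac d2w^{d-1}b\big)$. Odd powers of $b$ do not contribute. The even part of the polynomial is $-3ab^2+3ab^2=0$ for $d=3$, and $-6a^2b^2-b^4+6a^2b^2+2b^4=b^4$ for $d=4$.
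\end{proof}

Propositions~\ref{Prop_lower} and~\ref{Prop_upper} and Lemma~\ref{Lemma_identity} show that the array $f^t$ satisfies
\begin{equation}\label{eqSandwich}
\bar e(t)\le\cB_t\le\cB(m_+)\le\liminf_{n\to\infty}e_n(0).
\end{equation}
The case $t=0$ shows that $e_0=\lim e_n(0)$ exists. We have $e_0>0$ by a union bound, because each of the $2^n$ configurations violates $\mathrm{Bin}(dn/2,1/2)$ edges of $\G_0(n)$ and $d>2$. Coupling the signs shows that $\bar e$ is continuous, and clearly $\bar e(1)=0$. Thus,
\begin{equation}\label{eqCrit}
t_*=\max\{t\in[0,1]:\bar e(t)=e_0\}<1,\qquad\text{and}\qquad\bar e(t)<e_0\quad\text{for all }t>t_*.
\end{equation}
Fix a sequence $t\downarrow t_*$ along which $f^t$ converges in law, and call the limit the {\em critical array}. It is $t_*$-stationary, and \eqref{eqSandwich} implies that
\begin{equation}\label{eqOptimal}
\cB_{t_*}=\cB(m_+)=e_0.
\end{equation}
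For the rest of this section $\lambda$ refers to the critical array, and $b,w$ to $t=t_*$. The first proposition says that the transition is continuous, in the sense that the critical array does not notice the bias.

\begin{proposition}\label{Prop_sym}
We have $\lambda(by)=0$ for all $y\in\cA$.
\end{proposition}

The second proposition describes the ground states. To state it we need some terminology. A {\em constraint system} $\Phi$ on a graph consists of a non-empty set of {\em allowed} spins at each vertex and a set of allowed pairs of spins on each edge, which projects onto the allowed spins at both ends. A {\em solution} is a configuration that uses allowed spins and pairs only. On a tree, every solution on a subtree extends to a solution on the whole tree.

A vertex is {\em soft} if both spins are allowed, and {\em frozen} otherwise. A {\em conflict} between two vertices of a tree is a pair of allowed spins, one for each, that occurs in no solution. For $d=4$ a {\em free block} is a single soft vertex. For $d=3$ it is a pair of soft vertices joined by a positive edge on which only equal spins are allowed. In both cases we require that all neighbors outside the block are frozen, and that for each vertex $v$ of the block the sum of $J_{uv}\sigma_u$ over its frozen neighbors $u$ vanishes.

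The {\em ideal system} on a forest $T$ is obtained by projecting the set $\cS$ of ground states of the $t_*$-patch, under the critical array, to the vertices and edges of $T$.

\begin{proposition}\label{Prop_local}
There is $p>0$ such that for every $R\ge2$ the ideal system $\Phi$ on two disjoint $R$-balls has the following properties.
\begin{description}
\item[GS1] Almost surely, any two solutions on a subtree that agree on all vertices of degree less than $d$ in that subtree violate the same number of its edges.
\item[GS2] The joint law of the edge signs and $\Phi$ can be generated as follows. Choose $\tau_v\in\spins$ independently and uniformly at the two centers, and extend $\tau$ by $\tau_u\tau_v=J_{uv}$. Then multiply the spins of a constraint system $\tilde\Phi$, independent of $\tau$, by $\tau$.
\item[GS3] For $1\le k\le R$ the expected number of conflicts between a center and the vertices at distance $k$ from it is at most $4d$.
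\item[GS4] Each center lies in a free block with probability at least $p$.
\end{description}
\end{proposition}

\subsection{Proof of Proposition~\ref{Prop_sym}}
We first show that $\|b^2\|=0$. For $d=4$ this follows from Lemma~\ref{Lemma_identity} and \eqref{eqOptimal}. For $d=3$ consider the mixture $\zeta=(1-\eps)m_++\eps\cdot1$. By \eqref{eqRules},
$$\cB(\zeta)=\lambda\big((a+\eps(1-a))^3\big)-\tfrac32(1-\eps)^2\lambda(m_+a).$$
Proposition~\ref{Prop_lower} and \eqref{eqOptimal} show that the derivative at $\eps=0$ is not positive. Using \eqref{eqEdge}, we get
$$0\ge\lambda\big(a^2(1-a)\big)+\lambda(m_+a)=\lambda\big((a^2-w^2)(1-a)\big)=-\lambda\big(b^2(1-a)\big)=\langle b,(1-a)b\rangle.$$
Lemma~\ref{Lemma_forms} now gives $\sum_s\|m_sb-b\|^2\le4\langle b,(1-a)b\rangle\le0$. Hence $\|m_+b-m_-b\|=0$, and so $\|b^2\|=0$.

Let $g(\tau)=3\cdot\one\{\tau=-1\}$, a rooted gadget without inputs. By Cauchy--Schwarz $\langle b^2,1-g^*\rangle=0$, that is, $\lambda(b^2)=\lambda(b^2g)$. In $m_sm_{s'}g$ the optimal root spin is always $+1$. So {\bf CA4} shows that $\lambda(m_sm_{s'}g)$ is a function of $s$ plus a function of $s'$, whence $\lambda(b^2g)=0$. Consequently $\|b\|^2=-\lambda(b^2)=0$. By Cauchy--Schwarz, $\lambda(by)=0$ for all $y\in\cA_0$. As $\lambda(b)=0$, the assertion follows.\qed

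\subsection{Proof of Proposition~\ref{Prop_local}}
By \eqref{eqCavity} and \eqref{eqProbe}, replacing a leaf of a $t_*$-patch and its $d-1$ legs by a single leg does not change the joint law of the other edge signs and the ground states on the other vertices. Hence, the ideal system on a tree restricts to the ideal system on any subtree. The same holds for a component of a forest, by the following lemma.

\begin{lemma}\label{Lemma_product}
Suppose that $H=H_1(\alpha_1,\sigma_1)+H_2(\alpha_2,\sigma_2)$ with disjoint spins and inputs. Then almost surely $\cS$ is the product of its two projections. The first projection is distributed as the set of ground states of $H_1$ alone.
\end{lemma}
\begin{proof}
Perturb $H$ by $\eta_1\varphi_1(\alpha_1)+\eta_2\varphi_2(\alpha_2)$. By {\bf CA4} the resulting value of $\Lambda$ is the sum of the values for $H_1+\eta_1\varphi_1$ and $H_2+\eta_2\varphi_2$. So \eqref{eqProbe} gives the second assertion, as well as
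$$\Erw\big[\min_{\cS}(\varphi_1+\varphi_2)-\min_{\cS}\varphi_1-\min_{\cS}\varphi_2\big]=0.$$
The integrand is non-negative and thus vanishes almost surely. Let each $\varphi_i$ run over the indicators of the complements of single points.
\end{proof}

\begin{proof}[Proof of {\bf GS1}]
Consider one ball and fix its signs, a vertex $v$ and a spin $s$. Once we substitute $\alpha_v=s$, the energy splits into a sum over the branches at $v$. By Lemma~\ref{Lemma_product} the ground states of this sum form a product over the branches. They coincide with $\{\alpha\in\cS:\alpha_v=s\}$ unless that set is empty. Thus, almost surely $\cS$ is closed under exchanging a branch at $v$ between two elements that agree at $v$.

Adding one edge at a time, we conclude that every solution of $\Phi$ on the ball belongs to $\cS$. Two solutions as in {\bf GS1} can be extended to the ball in the same way. The extensions are ground states and agree on all vertices with legs. So they violate equally many edges.
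\end{proof}

\begin{proof}[Proof of {\bf GS2}]
Fix the signs of the edges. If we regard the vertex of a leg as the root, Proposition~\ref{Prop_sym} says that making the sign of this leg unbiased does not change the average of the left side of \eqref{eqProbe}, for any $\varphi$ and $\eta$. Hence, we may make all legs unbiased without changing the law of $\cS$. The substitution $\alpha_v\mapsto\tau_v\alpha_v$ then turns all edges positive and preserves the law of the signs of the legs.
\end{proof}

\begin{proof}[Pro of {\bf GS3}]
Let $\cN$ be the set of all $y\in\cA_0$ such that $\lambda(yz)=|z|\lambda(y)$ for all $z\in\cA$, and write $\equiv$ for equality modulo $\cN$. The set $\cN$ is an ideal. By \eqref{eqRules}, $y\in\cN$ implies $Dy\in\cN$ and $\lambda(Dy)=\lambda(y)$. Therefore, adding $y\in\cN$ to $\zeta$ changes $\cB(\zeta)$ by $d\lambda(y)-\frac d2\cdot2\lambda(y)=0$.

Put $z_0=a^{d-1}$ and define the linear map $Py=a^{d-2}Dy$, which is symmetric with respect to $Q$. Proposition~\ref{Prop_sym} allows us to replace $w$ by $a$ in \eqref{eqCavity} and \eqref{eqEdge}. This gives
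\begin{equation}\label{eqFixed}
Dz_0\equiv a,\qquad P^jz_0\equiv z_0,\qquad \cB(z_0)=\cB(m_+)=e_0.
\end{equation}
For $\eta>0$ let $h$ be the uniform mixture of the two rooted gadgets $\eta\one\{\tau\ne s\}$, $s=\pm1$, and let $y_0=z_0(h-1)$. Let $\pi$ be a polynomial with non-negative coefficients and put $y=\pi(P)y_0$. Then
$$z_0+\eps y\equiv(1-\eps\pi(1))z_0+\eps\pi(P)(z_0h),$$
which is a mixture for small $\eps>0$. Thus $\cB(z_0+\eps y)\le\cB(z_0)$ by Proposition~\ref{Prop_lower}. On the other hand, \eqref{eqFixed} shows that the term linear in $\eps$ vanishes and that
$$\cB(z_0+\eps y)-\cB(z_0)=\frac{d\eps^2}2\big[(d-1)Q(y,Py)-Q(y,y)\big]+O(\eps^3).$$
Hence,
\begin{equation}\label{eqStable}
(d-1)Q(y,Py)\le Q(y,y).
\end{equation}

Now, $Q(y_0,P^jy_0)$ is the mixed second difference of $\Lambda$, for the $0$-patch on a path of length $j+1$, with respect to placing $h$ at the two ends. Let $\varphi_1,\varphi_2$ be the indicators that the two ends differ from prescribed spins $s_1,s_2$. Then $\min_\cS(\varphi_1+\varphi_2)-\min_\cS\varphi_1-\min_\cS\varphi_2$ is the indicator that $(s_1,s_2)$ is a conflict. So by \eqref{eqProbe} and the proofs of {\bf GS1} and {\bf GS2}, the limit
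$$q_j=\lim_{\eta\downarrow0}\eta^{-1}Q(y_0,P^jy_0)\in[0,1]$$
equals one quarter of the expected number of conflicts between two given vertices at distance $j+1$.

Since $Q$ is positive semidefinite on $\cA_0$, so is the matrix $(q_{i+j})_{i,j\geq0}$. As the $q_j$ are bounded, they are the moments of a finite measure $\nu$ on $[-1,1]$. Taking $\pi(x)=(1+x)^i$ in \eqref{eqStable}, we find that
$$\int(1+x)^{2i}\big(1-(d-1)x\big)\,\mathrm d\nu(x)\ge0\qquad\text{for all }i.$$
Hence $\nu$ has no mass above $1/(d-1)$. Because its odd moments are non-negative, it has no mass below $-1/(d-1)$ either. Thus $q_j\le(d-1)^{-j}$, and the expectation in {\bf GS3} equals $4d(d-1)^{k-1}q_{k-1}\le4d$.
\end{proof}

\begin{proof}[Proof of {\bf GS4}]
By {\bf CA2}, the gadget $(d+1)\one\{\sigma\ne s\}$ pins its input to $s$. So {\bf CA4} implies that $\Erw f_m(\gamma)=2\kappa m$ for a uniformly random $\gamma\in\spins^m$, with a constant $\kappa\ge0$. If $\kappa=0$, then all $f_m$ vanish and $e_0=\cB(m_+)=0$. Hence $\kappa>0$.

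With positive probability some $\gamma$ satisfies $f_m(\gamma)\ge2\kappa m$. In this case let $\chi$ minimize $f_m(\chi)+\kappa\,\mathrm{dist}(\chi,\gamma)$, with the Hamming distance, and let $A$ be the set of coordinates where $\chi$ and $\gamma$ differ. Then $f_m(\chi)\le\kappa m$, so that $|A|\ge\kappa m/d$ by {\bf CA2}. Moreover, writing $\chi^I$ for $\chi$ with the coordinates in $I$ flipped, we have
\begin{equation}\label{eqSharp}
f_m(\chi^I)\ge f_m(\chi)+\kappa|I|\qquad\text{for all }I\subset A.
\end{equation}
Consequently, there exist deterministic $m,\chi,A$, with $|A|$ of any desired size, such that \eqref{eqSharp} holds with positive probability. Pin the inputs outside $A$ to $\chi$.

Start from one vertex if $d=4$, and from a positive edge if $d=3$. Give each of these vertices equally many positive and negative further edges, four in total. At the end of each of the four edges place the top of a complete $(d-1)$-ary tree of depth $r$ with positive edges. Attach the legs of this patch to $A$, with signs that are satisfied if the trees are all plus and the inputs equal $\chi$.

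On the event \eqref{eqSharp}, a minus spin at a leaf costs at least $x_0=(d-1)\min\{1,\kappa\}$ more than this reference state. Inductively, a minus spin at height $i+1$ costs at least $x_{i+1}=(d-1)\min\{1,x_i\}$ within its subtree. For $r$ large in terms of $\kappa$ we have $x_r=d-1>1$, while a minus spin at a top saves at most one edge outside its tree. So all four tops are plus in every ground state, and the initial vertices form a free block. By Lemma~\ref{Lemma_product} the probability of this outcome is the same without the pins. Since $t_*<1$, the required signs have positive probability. By consistency under restriction, the resulting bound does not depend on $R$.
\end{proof}

\section{Balancing the ground states}\label{Sec_balance}

\subsection{Outline}
Proposition~\ref{Prop_local} enables us to build bisections without raising the energy.

\begin{proposition}\label{Prop_balance}
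There is $t>t_*$ such that for all large $j$, with probability at least $p/2$, the graph $G_j$ from Proposition~\ref{Prop_upper} has a configuration $\sigma$ with $|\sum_v\sigma_v|\le2$ and $H_{G_j}(\sigma)\le\min H_{G_j}+o(n_j)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm_sg}]
The existence of $e_0$ was shown in \eqref{eqSandwich}, and Corollary~\ref{Cor_mono} gives $e_0\le\liminf e_n(-1)$. Let $t$ be as in Proposition~\ref{Prop_balance}. By Proposition~\ref{Prop_upper}(i), with probability at least $p/2$ the balanced and the unconstrained minimum on $\G_t(n_j)$ differ by $o(n_j)$. Both are concentrated by Fact~\ref{Fact_Azuma}, and thus $\beta_{n_j}(t)\le e_{n_j}(t)+o(1)$. Corollary~\ref{Cor_mono} and \eqref{eqCrit} now yield
$$\limsup_{j\to\infty}\beta_{n_j}(1)\le\limsup_{j\to\infty}\beta_{n_j}(t)\le\bar e(t)<e_0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
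By Fact~\ref{Fact_Azuma}, and because the pairing is simple with probability bounded away from zero, w.h.p.\ we have $\BW(\GG)=n\beta_n(1)+o(n)$ and $\MC(\GG)=dn/2-ne_n(-1)+o(n)$. Apply Theorem~\ref{Thm_sg}.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_balance}}
We view a constraint system as a 2-SAT formula. A {\em literal} is a pair $(v,s)$ of a soft vertex and a spin; it is {\em true} in $\sigma$ if $\sigma_v=s$. For adjacent soft vertices we write $(u,s)\to(v,s')$ if the pair $(s,-s')$ is not allowed on $uv$. This is equivalent to $(v,-s')\to(u,-s)$. Let $\mathrm{out}(\ell)$ be the set of literals reachable from $\ell$, including $\ell$ itself.

A {\em chain} $C$ is a sequence of literals on distinct vertices, each reachable from its predecessor. In any solution, an initial segment of $C$ is false and the rest is true. Let $\mathrm{disc}(C)$ be the maximum of $|\sum_{v\in C}\sigma_v|$ over all assignments of this form. A construction on a ball is {\em covariant} if it depends only on the constraint system and on independent labels, and if in law it commutes with exchanging the two spins at any set of vertices.

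\begin{lemma}\label{Lemma_chain}
For every $\eps>0$ there is $L$, independent of $R$, such that every covariantly chosen chain $C$ in the ideal system satisfies $\Erw[\mathrm{disc}(C)\mid\tilde\Phi,\text{labels}]\le\eps|C|+2L$.
\end{lemma}
\begin{proof}
By {\bf GS2} we may choose the chain $(v_i,s_i)_i$ in $\tilde\Phi$ and then multiply by $\tau$, where $\Erw[\tau_u\tau_v]=t_*^{\mathrm{dist}(u,v)}$. For any $L$ of its vertices and any $r\geq1$,
$$\Erw\Big(\sum_is_i\tau_{v_i}\Big)^2\le L\big(d^{r+1}+t_*^rL\big).$$
Since $t_*<1$, this is at most $\eps^2L^2$ for suitable $r$ and $L$. Cut $C$ into segments of length $L$ and a shorter remainder. In each admissible assignment, the truth value is constant on all segments but one. The exceptional segment and the remainder contribute at most $2L$.
\end{proof}

\subsubsection*{The parameters}
Put $\eps=p/20$ and take $L$ from Lemma~\ref{Lemma_chain}. Let $q=\eps/(2L)$, and choose integers $r,k\geq1$ with $(1-q)^r\le\eps$ and $8dL/(k+1)\le\eps$. Let $K$ be the number of vertices of a $(k+r)$-ball and put $R=4K$. Finally, let $\xi>0$ be sufficiently small in terms of all these numbers.

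Choose $\gamma>0$ such that, with probability at least $1-\xi/2$, the profile of the $t_*$-patch on two $R$-balls under the critical array has no value in $(0,2\gamma]$. On $G=G_j$ define a constraint system $\Phi$ by allowing those spins and pairs for which the profile of $\hat H_j$ is at most $\gamma$. The set where a function is at most $\gamma$ is stable under small perturbations if the function has no value in $(0,2\gamma]$. So by Proposition~\ref{Prop_upper}(ii) and the definition of the critical array we can fix $t>t_*$ such that for all large $j$,
\begin{equation}\label{eqClose}
\begin{minipage}{0.85\textwidth}
the signs and $\Phi$ on the neighborhoods of radius $R$ of two random vertices of $G$ are within $\xi$ in total variation of the signs and the ideal system on two $R$-balls.
\end{minipage}
\end{equation}
Let $N$ be the number of vertices of $G$.

\subsubsection*{Resetting the soft spins}
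Call a vertex {\em good} if its neighborhood of radius $K$ is a $K$-ball on which the conclusion of {\bf GS1} holds. Call a literal $\ell$ {\em small} if its vertex is good and $|\mathrm{out}(\ell)|\le K$. Let $\sigma^0$ minimize $\hat H_j$. Then $\sigma^0$ is a solution of $\Phi$, and $H_G(\sigma^0)\le\min H_G+o(n_j)$. Give the literals independent uniform labels in $[0,1]$. Starting from $\sigma^0$, go through the small literals in the order of their labels, and for each small $\ell$ make all of $\mathrm{out}(\ell)$ true. This is the familiar propagation step for 2-SAT~\cite{EIS}. Let $\sigma^1$ be the outcome.

Each step is well defined. Indeed, $\mathrm{out}(\ell)$ lies in the interior of the $K$-ball around the vertex of $\ell$, and $\ell$ extends to a solution on that ball, in which all of $\mathrm{out}(\ell)$ is true. Each step also produces a solution. For an edge with both ends in $\mathrm{out}(\ell)$ this follows from the extension just mentioned. If only one end is in $\mathrm{out}(\ell)$, then its spin is compatible with every allowed spin of the other end. Finally, {\bf GS1} shows that the step preserves the number of violated edges. Hence $\sigma^1$ is a solution, and
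\begin{equation}\label{eqSameEnergy}
H_G(\sigma^1)=H_G(\sigma^0).
\end{equation}

Partition the vertices outside free blocks into three sets. The set $U_1$ consists of the frozen vertices and those with a small literal, $U_2$ of the remaining good vertices, and $U_3$ of the rest. By {\bf GS1} and \eqref{eqClose} we have $\Erw[|U_3|/N]\le\xi$.

\begin{lemma}\label{Lemma_U1}
We have $\Erw\big|N^{-1}\sum_{v\in U_1}\sigma^1_v\big|\le\sqrt{2\xi}$.
\end{lemma}
\begin{proof}
The final spin of a vertex $v$ with a small literal is set by the last small literal that reaches $v$. So it does not depend on $\sigma^0$. Thus $g_v=\one\{v\in U_1\}\sigma_v^1$ is a function of the signs, of $\Phi$ and of the labels within distance $R$ of $v$. It changes sign if we exchange the two spins, along with their labels, throughout this ball. By {\bf GS2} the ideal law is invariant under this operation on just one of the two balls. Hence \eqref{eqClose} gives $\Erw[g_vg_{v'}]\le2\xi$ for two random vertices $v,v'$. Apply Cauchy--Schwarz.
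\end{proof}

The vertices of $U_2$ need not be movable by local changes. But they are forced to be almost balanced.

\begin{lemma}\label{Lemma_U2}
We have $\Erw\big|N^{-1}\sum_{v\in U_2}\sigma^1_v\big|\le5\eps$.
\end{lemma}
\begin{proof}
Call an edge {\em rigid} if both ends are soft and exactly two pairs are allowed, and call the components of the rigid edges {\em classes}. Each literal is equivalent to one literal at every other vertex of its class. We distribute $U_2$ over weighted chains, making all choices covariantly by means of fresh independent labels.

Suppose first that the class of $v\in U_2$ has at least $r$ vertices. Mark every vertex of $G$ independently with probability $q$, and assign $v$ to a marked vertex that can be reached along at most $r$ rigid edges. This is possible with probability at least $1-(1-q)^r\geq1-\eps$. The vertices assigned to a given marked vertex carry a chain of equivalent literals, to which we give weight $1$.

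Now suppose that the class of $v\in U_2$ has fewer than $r$ vertices. As neither literal of $v$ is small, the choice of $K$ ensures that each of them starts an implication path along a geodesic of length $k+r$. Any common initial segment of these two geodesics consists of rigid edges. So they separate after fewer than $r$ steps, at a vertex $z$ in the class of $v$, where they carry opposite literals. Replacing one of the two remaining arms by its contrapositive, we obtain an implication path through $z$ with at least $k$ edges on either side. Assign $v$ to each of its $k+1$ subpaths of length $k$ that contain $z$. Every vertex assigned to a given path of length $k$ has a literal equivalent to one on this path. Hence these vertices carry a chain, to which we give weight $1/(k+1)$.

Each assigned vertex has total weight one. Writing $w_C$ for the weights and $U'$ for the set of unassigned vertices of $U_2$, we obtain
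\begin{equation}\label{eqChains}
\Big|\sum_{v\in U_2}\sigma^1_v\Big|\le|U'|+\eps N+\sum_Cw_C\big(\mathrm{disc}(C)-\eps|C|\big).
\end{equation}
Charge each chain to its marked vertex or to the first vertex of its path. The total charged to a vertex in the last sum is bounded in terms of $K$, and it is determined by the neighborhood of radius $R$ of that vertex. In the ideal system, distinct implication paths of length $k$ from the center yield distinct conflicts. So by {\bf GS3} and Lemma~\ref{Lemma_chain} the expected charge of the center is at most
$$2L\Big(q+\frac{4d}{k+1}\Big)\le2\eps.$$
For small $\xi$, \eqref{eqClose} therefore bounds the expected charge of a random vertex of $G$ by $3\eps$. Since $\Erw[|U'|/N]\le\eps$, the assertion follows from \eqref{eqChains}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_balance}]
Let $Z$ be the number of vertices in free blocks and let $S$ be the sum of $\sigma^1_v$ over all other vertices. For small $\xi$, {\bf GS4} and \eqref{eqClose} give $\Erw[Z/N]\ge p-\eps$, while Lemmas~\ref{Lemma_U1} and~\ref{Lemma_U2} give $\Erw[|S|/N]\le7\eps$. Hence
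$$\pr[Z>|S|]\ge\Erw\big[(Z-|S|)/N\big]\ge p/2.$$
The free blocks are disjoint and pairwise non-adjacent, as all their neighbors are frozen. The solution $\sigma^1$ is constant on each of them, and flipping a block does not change $H_G$. Start with all blocks minus and flip them to plus one by one. Then the sum of the spins runs from $S-Z$ to $S+Z$ in steps of at most $4$. If $Z>|S|$, one of these configurations satisfies $|\sum_v\sigma_v|\le2$. By \eqref{eqSameEnergy} it violates $H_G(\sigma^0)\le\min H_G+o(n_j)$ edges.
\end{proof}

\end{document}
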